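\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diverg}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[The Landau--Lifshitz--Gilbert Flow and Partial Regularity]{Partially Regular Solutions of the Landau--Lifshitz--Gilbert Equation in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Landau--Lifshitz--Gilbert flow on a Riemannian manifold of any dimension $n\ge3$, with values in any closed manifold. We prove a small energy regularity theorem for its Ginzburg--Landau approximation, although no parabolic monotonicity formula is available. It follows that every initial map of finite energy has a global weak solution which is smooth outside a closed set of locally finite $n$-dimensional parabolic Hausdorff measure. This extends the theorem of Chen and Struwe on the harmonic map heat flow. It also removes the restriction $n\le4$ from the results of Melcher and Wang for the two-sphere.
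\end{abstract}

\maketitle

\section{Introduction}

The magnetization of a ferromagnet is a map $u$ into $S^2$ which evolves by the Landau--Lifshitz--Gilbert equation
\begin{equation}\label{eq:LLG}
 \p_tu=-\alpha\,u\times(u\times\Delta u)+\beta\,u\times\Delta u,\qquad \alpha>0,\quad\beta\in\R.
\end{equation}
For $\beta=0$ this is the heat flow of harmonic maps. In that case Chen and Struwe \cite{CS} constructed partially regular global weak solutions, in every dimension and for every closed target. Their proof rests on Struwe's parabolic monotonicity formula \cite{Str} and on the Bochner inequality. Neither is available when $\beta\ne0$.

Global weak solutions of \eqref{eq:LLG} were obtained in \cite{AS,GH} by using the symmetry of the sphere. Moser \cite{Mo} observed that in dimensions $n\le4$ one can work with an elliptic monotonicity formula on time slices, and proved partial regularity under a stationarity condition. Partially regular solutions were then constructed by Melcher \cite{Me1} for $n=3$ and by Wang \cite{Wa} for $n\le4$. Singularities do form in these dimensions \cite{DW}. In higher dimensions, Liu \cite{Liu} studied weak solutions which are assumed to be stationary, and global smooth solutions exist for data that are small in a scale invariant norm \cite{Me2,LLW,GL}. To our knowledge, the existence of partially regular solutions for large data has remained open for all $n\ge5$. In this article we solve this problem, for general targets.

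We first fix the setting. Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge3$ without boundary. It need not be compact or complete, so open subsets of $\R^n$ are allowed. Let $N\subset\R^K$ be a smooth closed submanifold. The energy and the tension field of a map $u\colon M\to N$ are
\[
 E(u)=\frac12\int_M|\na u|^2,\qquad \tau(u)=\Delta u+A(u)(\na u,\na u),
\]
where $A$ is the second fundamental form, with the sign that makes $\tau(u)$ the tangential part of $\Delta u$. Let $G$ be a smooth field of endomorphisms of $TN$, not necessarily symmetric, such that for some $\lambda\in(0,1]$
\begin{equation}\label{eq:coercive}
 \langle G\xi,\xi\rangle\ge\lambda|\xi|^2\qquad\text{for all }\xi.
\end{equation}
We study the flow
\begin{equation}\label{eq:flow}
 G(u)\p_tu=\tau(u).
\end{equation}
If $(N,J)$ is almost Hermitian, the choice $G=(\alpha+\beta J)^{-1}$ gives the Landau--Lifshitz flow $\p_tu=\alpha\tau(u)+\beta J\tau(u)$. For $N=S^2$ this is \eqref{eq:LLG}. A \emph{weak solution} is an $N$-valued map with $\na u,\p_tu\in L^2_\loc$ which satisfies \eqref{eq:flow} in the sense of distributions.

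As in \cite{CS}, we relax the constraint. Choose $d_0>0$ such that the nearest point projection $\Pi$ is smooth on the $4d_0$-neighborhood of $N$. Put $F=\chi(\dist^2(\cdot,N))$, where $\chi$ is smooth and nondecreasing, $\chi(s)=s/2$ for $s\le d_0^2$, and $\chi$ is constant for $s\ge4d_0^2$. Extend $G$ by the identity on the normal spaces. Using $\Pi$ and a cutoff function, extend it further to a smooth matrix field on $\R^K$ which satisfies \eqref{eq:coercive} and is the identity outside a compact set. For $\ep>0$ and $\R^K$-valued maps, set
\[
 e_\ep(u)=\frac12|\na u|^2+\frac{F(u)}{\ep^2},\qquad \tau_\ep(u)=\Delta u-\frac{\na F(u)}{\ep^2}.
\]
The approximate equation is
\begin{equation}\label{eq:GL}
 G(u)\p_tu=\tau_\ep(u).
\end{equation}
Its solutions are always taken in the class $H^{2,1}_\loc$, which means that $u,\na u,\na^2u,\p_tu\in L^2_\loc$. They are not assumed to be bounded or continuous.

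For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$. These are the balls of the parabolic metric, whose $n$-dimensional Hausdorff measure we denote by $\mathcal P^n$. We write
\[
 [h]_{z,r}=\frac1{2r^n}\int_{Q_r(z)}h.
\]
If $h$ does not depend on time, then $[h]_{z,r}=r^{2-n}\int_{B_r(x)}h$. Our first result says that smallness of the energy at a single scale implies its decay at all smaller scales.

\begin{thm}\label{thm:small}
For every open set $U\Subset M$ there are $\theta_0,r_0,C>0$, independent of $\ep$, with the following property. Let $z=(x,t)$, $r\le r_0$ and $B_r(x)\subset U$. If $u$ solves \eqref{eq:GL} in $Q_r(z)$ and $[e_\ep(u)]_{z,r}\le\theta_0$, then
\[
 [e_\ep(u)]_{z',s}\le C\Big(\frac sr\Big)^{3/2}[e_\ep(u)]_{z,r}\qquad\text{for all }z'\in Q_{r/2}(z),\ 0<s\le\frac r2.
\]
\end{thm}

The proof starts from an idea used by Jost, Wu and Zhu \cite{JWZ} for the sigma model with gravitino, and earlier by Wang and Xu \cite{WX} for Dirac-harmonic maps. There the fields coupled to the map contribute a term without sign to the elliptic monotonicity formula. If these fields are sufficiently integrable, the term is bounded by a positive power of the radius, and partial regularity follows. Here the role of the coupled field is played by $f=G(u)\p_tu$. On a time slice the error is
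\[
 \int_0^R\Big(s^{4-n}\int_{B_s(x)}|f|^2\Big)^{1/2}\frac{\dd s}s,
\]
see Proposition \ref{prop:mono}. The energy inequality gives only $f\in L^2$, which is the reason for the restriction $n\le4$ in earlier work.

We do not try to improve the integrability of $f$. We use the almost monotonicity only at those points where the integrand decays like a power of $s$. The other points carry a negligible fraction of the energy. At the good points, an induction over scales which starts below the scale $\ep$ shows that $u$ is close to its mean value. Together these facts give a superlinear inequality, Proposition \ref{prop:super}, which allows us to linearize the flow. This leads to our main theorem.

\begin{thm}\label{thm:main}
Let $n\ge3$ and let $u_0\in H^1_\loc(M,N)$ have finite energy. Then \eqref{eq:flow} has a weak solution $u$ on $M\times(0,\infty)$ with the following properties.
\begin{enumerate}
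\item For every $T<\infty$ we have $u-u_0\in L^\infty(0,T;H^1_0(M))\cap H^1(0,T;L^2(M))$. Moreover $u(0)=u_0$, and
\[
 E(u(t))+\int_0^t\!\!\int_M\langle G(u)\p_tu,\p_tu\rangle\le E(u_0)\qquad\text{for all }t\ge0.
\]
\item The map $u$ is smooth outside a relatively closed set $\Sigma\subset M\times(0,\infty)$ of locally finite $\mathcal P^n$-measure.
\item For every $t>0$, the slice $\Sigma_t=\{x:(x,t)\in\Sigma\}$ has locally finite $\mathcal H^{n-2}$-measure.
\end{enumerate}
\end{thm}

On a bounded domain, (1) includes the Dirichlet condition $u=u_0$ on the boundary. For the heat flow, (3) is due to Cheng \cite{Ch}. The behavior for large times is also the same as for the heat flow.

\begin{thm}\label{thm:long}
The solution in Theorem \ref{thm:main} can be chosen so that the following hold.
\begin{enumerate}
\item If $M=\R^n$, then $u$ is smooth for $t>CE(u_0)^{2/(n-2)}$, where $C=C(n,N,G)$.
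\item If $M$ is closed, then every sequence $t_j\to\infty$ has a subsequence along which $u(t_j)$ converges weakly in $H^1$ to a weakly harmonic map. This map is smooth outside a closed set of finite $\mathcal H^{n-2}$-measure.
\end{enumerate}
\end{thm}

These theorems concern the interior regularity of limits of \eqref{eq:GL}. We do not treat regularity at the boundary, or weak solutions obtained in other ways.

In Section \ref{sect:small} we prove a linearization lemma and the estimates on time slices, and combine them to obtain Theorem \ref{thm:small}. In Section \ref{sect:exist} we solve \eqref{eq:GL}, let $\ep\to0$, and deduce Theorems \ref{thm:main} and \ref{thm:long}.

\section{Regularity of approximate solutions with small energy}\label{sect:small}

Fix $U\Subset M$. The balls in the statements of this section are contained in $U$ and have radius at most $r_0$. The number $r_0$ is smaller than the injectivity radius on $\overline U$ and will be decreased finitely many times. In particular, volume bounds and Poincar\'e inequalities hold with uniform constants. Constants may depend on $U,g,N,F,G$, but never on $\ep$ or $u$. We abbreviate $e=e_\ep(u)$ and $|\xi|_*=\min\{|\xi|,1\}$.

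The function $\sqrt F$ is Lipschitz, so $|\na F|^2\le CF$. We have $F\ge c\min\{\dist^2(\cdot,N),1\}$, and $|\na F|^2=2F$ on the $d_0$-neighborhood of $N$. Let $P(y)$ be the orthogonal projection onto $T_{\Pi(y)}N$, multiplied by a cutoff function which equals $1$ near $N$. Thus $P$ is a smooth, compactly supported field of symmetric matrices, and
\begin{equation}\label{eq:P}
 P\,\na F=0\ \text{ on }\R^K,\qquad P+D^2F=I\ \text{ on }N.
\end{equation}

We begin with a blow-up argument of the kind used in \cite{HKL,Ev}. We allow a source term so that the result also applies to maps which do not depend on time.

\begin{lemma}\label{lem:linear}
There is $C_0$ such that for every $\sigma\in(0,\frac14)$ there is $\delta\in(0,1)$ with the following property. Let $0<r,m\le\delta$, and let $u\in H^{2,1}_\loc(Q_r(z))$ satisfy $G(u)\p_tu+f=\tau_\ep(u)$ with
\[
 \big[e+r^2|\p_tu|^2\big]_{z,r}\le m,\qquad r^2\big[|f|^2\big]_{z,r}\le\delta m.
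\]
Let $\bar u$ be the mean of $u$ on $Q_r(z)$, and assume that either
\begin{itemize}
\item[(a)] $r\le\delta\ep$, or
\item[(b)] $r\ge\ep/\delta$ and $\big[|u-\bar u|_*\,e\big]_{z,r}\le\delta m$.
\end{itemize}
Then $[e]_{z,\sigma r}\le C_0\sigma^2m$.
\end{lemma}

\begin{proof}
Fix $\sigma$ and consider a sequence satisfying the hypotheses with $\delta=\delta_k\to0$. We rescale in normal coordinates and obtain $u_k,f_k,\ep_k,m_k$ on $Q_1\subset\R^{n+1}$, with metrics converging smoothly to the Euclidean one. Write $e_k=e_{\ep_k}(u_k)$. Arguing by contradiction, it suffices to show that along a subsequence
\begin{equation}\label{eq:goal}
 \limsup_{k\to\infty}\frac1{m_k}\int_{Q_\sigma}e_k\le C\sigma^{n+2},
\end{equation}
with $C$ independent of $\sigma$ and of the sequence. We may assume that the same alternative holds for all $k$.

In case (a) put $c_k=\bar u_k$. In case (b), the Poincar\'e inequality and the bound $\int F(u_k)\le2\ep_k^2m_k$ give $\sqrt{F(\bar u_k)}\le C\sqrt{m_k}$. We then put $c_k=\Pi(\bar u_k)$, so that $|c_k-\bar u_k|\le C\sqrt{m_k}$ and
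\begin{equation}\label{eq:defect}
 \int_{Q_1}|u_k-c_k|_*\,e_k=o(m_k).
\end{equation}
In both cases $v_k=(u_k-c_k)/\sqrt{m_k}$ is bounded in $H^1(Q_1)$. Along a subsequence it converges to some $v$ weakly in $H^1$, strongly in $L^2$ and almost everywhere. We may also assume that $G(c_k)\to G_0$. Then $G(u_k)\to G_0$ boundedly almost everywhere. Note that $f_k/\sqrt{m_k}\to0$ in $L^2$.

We shall see that
\begin{equation}\label{eq:lin}
 G_0\p_tv=\Delta v.
\end{equation}
By \eqref{eq:coercive}, the system $\p_tv=G_0^{-1}\Delta v$ is strongly parabolic. It has constant coefficients, so
\begin{equation}\label{eq:linest}
 \sup_{Q_{1/2}}|\na v|^2\le C\int_{Q_1}|\na v|^2\le C.
\end{equation}
Fix $\zeta\in C_c^\infty(Q_{2\sigma})$ with $0\le\zeta\le1$ and $\zeta=1$ on $Q_\sigma$.

\emph{Case (a).} Here $\ep_k\to\infty$ and $\|\ep_k^{-2}\na F(u_k)\|_{L^2}\le C\ep_k^{-1}\sqrt{m_k}$, which gives \eqref{eq:lin}. Testing the equation with $\zeta v_k$, we find
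\begin{equation}\label{eq:strong}
 \int\zeta|\na v_k|^2\longrightarrow-\int\big\langle\zeta G_0\p_tv+\na\zeta\cdot\na v,\,v\big\rangle=\int\zeta|\na v|^2.
\end{equation}
The function $(F(u_k)/(\ep_k^2m_k))^{1/2}$ has $L^2(Q_1)$-norm at most $C$, and it differs from a constant by at most $C|v_k|/\ep_k$. Hence the integral of its square over $Q_\sigma$ is at most $C\sigma^{n+2}+o(1)$. With \eqref{eq:linest} this proves \eqref{eq:goal}.

\emph{Case (b).} Here $\ep_k\to0$, and we may assume $c_k\to c\in N$. In the identity
\[
 \frac{\na F(u_k)}{\sqrt{m_k}}=\Big(\int_0^1D^2F\big(c_k+s(u_k-c_k)\big)\dd s\Big)v_k,
\]
the left side tends to $0$ in $L^2$ and the right side tends to $(I-P(c))v$. So $v$ takes values in $T_cN$. Now test the equation with $P(u_k)\varphi$, where $\varphi\in C_c^\infty(Q_1,\R^K)$. The potential drops out by \eqref{eq:P}, and the term containing $DP$ is $O(m_k)$. Dividing by $\sqrt{m_k}$, we obtain $P(c)(G_0\p_tv-\Delta v)=0$ in the limit. Since $G_0=G(c)$ preserves $T_cN$, this is \eqref{eq:lin}.

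Next let $Y_k(y)=P(y)(y-c_k)+\na F(y)$. These vector fields are bounded in $C^2(\R^K)$. By \eqref{eq:P} they satisfy $Y_k(c_k)=0$, $DY_k(c_k)=I$ and $\langle Y_k,\na F\rangle=|\na F|^2$. Consequently
\[
 |DY_k(y)-I|\le C|y-c_k|_*,\qquad\big|\langle Y_k,\na F\rangle(y)-2F(y)\big|\le C|y-c_k|_*F(y),
\]
and $Y_k(u_k)/\sqrt{m_k}\to v$ in $L^2$. Testing with $\zeta Y_k(u_k)$ and using \eqref{eq:defect}, we get
\[
 2\int\zeta e_k=-\int\big\langle\zeta G(u_k)\p_tu_k+\zeta f_k+\na\zeta\cdot\na u_k,\,Y_k(u_k)\big\rangle+o(m_k).
\]
After division by $m_k$, the right side converges to $\int\zeta|\na v|^2$, as in \eqref{eq:strong}. Thus \eqref{eq:goal} follows from \eqref{eq:linest}.
\end{proof}

The difficulty is to verify the integral condition in (b). We do this on time slices. Until the proof of Theorem \ref{thm:small}, $u$ is an arbitrary $\R^K$-valued map of class $H^2$ on the ball under consideration, and $f=\tau_\ep(u)$. We write $u_{x,r}$ for the mean of $u$ on $B_r(x)$, and
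\[
 a(x,r)=\Big(r^{2-n}\int_{B_r(x)}e\Big)^{1/2},\qquad b(x,r)=\Big(r^{4-n}\int_{B_r(x)}|f|^2\Big)^{1/2}.
\]
The following almost monotonicity inequality is a version of those in \cite{Mo,Me1,Wa,JWZ}.

\begin{prop}\label{prop:mono}
For $0<r\le R$,
\begin{equation}\label{eq:mono}
 a(x,r)\le2a(x,R)+2\int_r^Rb(x,s)\frac{\dd s}s.
\end{equation}
\end{prop}

\begin{proof}
The tensor $T_{ij}=e\,g_{ij}-\langle\p_iu,\p_ju\rangle$ is of class $W^{1,1}$ and satisfies $\diverg T=-\langle f,\dd u\rangle$. Its trace is at least $(n-2)e$. The vector field $X=\frac12\na\dist^2(x,\cdot)$ satisfies $|X|\le s$ and $|\na X-I|\le Cs$ on $B_s(x)$. For almost every $s$, the divergence theorem gives
\[
 s\int_{\p B_s}e\ge\int_{\p B_s}T(X,X/s)\ge(n-2-Cs)\int_{B_s}e-s\int_{B_s}|f||\na u|.
\]
Hence $\p_s(a^2)\ge-2\Lambda a^2-2ab/s$ for a constant $\Lambda$. It follows that
\[
 \p_s\big(\exp(\Lambda s)\,a\big)\ge-\exp(\Lambda s)\,b/s
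\]
wherever $a>0$. If $a(x,r)>0$, then $a(x,\cdot)>0$ on $[r,R]$, and we can integrate over this interval. It remains to take $r_0$ so small that $\exp(\Lambda r_0)\le2$.
\end{proof}

\begin{Def}
A point $y$ is \emph{$(r,\kappa)$-tame} if $b(y,s)\le\kappa(s/r)^{1/2}$ for all $0<s\le3r$.
\end{Def}

This is a bound on a fractional maximal function of $|f|^2$. Discarding the set where a maximal function is large is familiar from Lipschitz truncation \cite{AF}, and a set where monotonicity fails is also estimated in \cite{Liu}. What we need is that the \emph{energy} of the discarded set is bounded by a power of $b^2$ greater than one.

\begin{lemma}\label{lem:cover}
Let $u\in H^2(B_{4r}(y))$ and $\kappa>0$. Let $Z$ be the set of points of $B_r(y)$ which are not $(r,\kappa)$-tame. Then
\[
 r^{2-n}\int_Ze\le C\big(a(y,4r)^2+\kappa^2\big)\Big(\frac{b(y,4r)}\kappa\Big)^{2+\frac2n}.
\]
\end{lemma}

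\begin{proof}
Put $q=\kappa^{-2}r^{4-n}\int_{B_{4r}(y)}|f|^2=4^{n-4}b(y,4r)^2/\kappa^2$. The claim is trivial if $q\ge1$, so assume $q<1$.

For $y'\in Z$, let $s(y')$ be the supremum of all $s\le3r$ with $b(y',s)>\kappa(s/r)^{1/2}$. By Vitali's lemma there are disjoint balls $B_{s_i}(y_i)$, with $y_i\in Z$ and $s_i=s(y_i)$, such that the balls $B_{5s_i}(y_i)$ cover $Z$. By continuity, $\int_{B_{s_i}(y_i)}|f|^2\ge\kappa^2r^{-1}s_i^{n-3}$. Therefore
\[
 \sum_i(s_i/r)^{n-3}\le q.
\]
If $n=3$, this shows that $Z$ is empty. If $n\ge4$, it gives $s_i/r\le q^{1/n}$, and so
\begin{equation}\label{eq:content}
 \sum_i(s_i/r)^{n-2}\le q^{1+\frac1n}.
\end{equation}

We claim that
\[
 \int_{B_{5s_i}(y_i)\cap B_r(y)}e\le C\big(a(y,4r)^2+\kappa^2\big)s_i^{n-2}.
\]
This is clear if $5s_i>3r$. Otherwise it follows from \eqref{eq:mono} with center $y_i$ and radii $5s_i$ and $3r$, because $b(y_i,s)\le\kappa(s/r)^{1/2}$ for $s_i<s\le3r$. Summing over $i$ and using \eqref{eq:content} proves the lemma.
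\end{proof}

The next proposition is the main step. Its hypothesis on $f$ involves only balls centered at the point $x$.

\begin{prop}\label{prop:point}
There are $\eta_0,C_*>0$ with the following property. Let $u\in H^2(B_{4R}(x))$ and $0<\eta\le\eta_0$. If $a(x,4R)\le\eta$ and $x$ is an $(R,\eta)$-tame Lebesgue point of $u$, then
\[
 |u(x)-u_{x,R}|\le C_*\eta.
\]
\end{prop}

\begin{proof}
Fix $\sigma\in(0,\frac14)$ with $C_0\sigma^2\le\frac14$. Let $\delta$ be given by Lemma \ref{lem:linear}, and assume $r_0\le\delta$. The constants $C$ below may depend on $\sigma$ and $\delta$, but not on $\eta_0$ or $C_*$.

\emph{Step 1: a family of balls.} Put $\kappa_s=\eta(s/R)^{1/4}$. We call a pair $(y,r)$ \emph{admissible} if $r>0$, $\dist(x,y)+r\le R$, and
\begin{itemize}
\item[(i)] $y$ is an $(r,\kappa_r)$-tame Lebesgue point of $u$;
\item[(ii)] $b(y',s)\le3^n\kappa_s$ for all $y'\in B_r(y)$ and $r\le s\le R$.
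\end{itemize}
If $\dist(y,y')\le2s$, then $B_s(y')\subset B_{3s}(y)$. So (i) alone implies
\begin{equation}\label{eq:recenter}
 b(y',s)\le3^{\frac{n-3}2}\kappa_r(s/r)^{1/2}\le3^n\kappa_s\qquad\text{if }0<s\le r\text{ and }\dist(y,y')\le2s.
\end{equation}
In particular $(x,R)$ is admissible. Every admissible pair $(y,r)$ has the following two properties.

First, (ii) and \eqref{eq:recenter} give $b(y,s)\le3^n\kappa_s$ for all $s\le R$. Since $a(y,R)\le Ca(x,4R)$, Proposition \ref{prop:mono} yields
\begin{equation}\label{eq:allscales}
 a(y,s)\le C\eta\qquad\text{for }0<s\le R.
\end{equation}

Second, if $\rho\le r/4$ and $y'\in B_\rho(y)$ is a $(\rho,\kappa_\rho)$-tame Lebesgue point, then $(y',\rho)$ is admissible. Indeed, $\dist(x,y')+\rho\le R$ and $B_\rho(y')\subset B_{2\rho}(y)\subset B_r(y)$. So condition (ii) for $(y',\rho)$ follows from \eqref{eq:recenter} when $\rho\le s\le r$, and from condition (ii) for $(y,r)$ when $s\ge r$.

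We shall prove that every admissible pair satisfies
\begin{equation}\label{eq:claim}
 |u(y)-u_{y,r}|\le C_*\eta.
\end{equation}
We use induction on $l\ge0$, the $l$-th statement being \eqref{eq:claim} for all admissible pairs with $r\le4^l\delta\ep$. Fix such a pair $(y,r)$. If $l\ge1$, assume the statement for $l-1$.

\emph{Step 2: decay of the energy at $y$.} We claim that
\begin{equation}\label{eq:decay}
 a(y,\sigma\rho)\le\tfrac12a(y,\rho)+C\eta(\rho/r)^{1/4}\qquad\text{if }\rho\le r/4\text{ and }\rho\notin(\delta\ep,\ep/\delta).
\end{equation}
We apply Lemma \ref{lem:linear} on $B_\rho(y)$, regarding $u$ as independent of time, with
\[
 m=a(y,\rho)^2+L\delta^{-1}\eta^2(\rho/r)^{1/2}.
\]
Here $L\ge1$ is the constant in \eqref{eq:badpart} below. By (i), $b(y,\rho)^2\le\eta^2\rho/r\le\delta m$. By \eqref{eq:allscales}, $m\le\delta$ if $\eta_0$ is small. If $\rho\le\delta\ep$, we are in case (a) and nothing else has to be checked. This is always so when $l=0$.

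Suppose now that $\rho\ge\ep/\delta$. Let $Z$ be the set of points of $B_\rho(y)$ which are not $(\rho,\kappa_\rho)$-tame. By (i),
\[
 b(y,4\rho)\le\kappa_r(4\rho/r)^{1/2}=2\kappa_\rho(\rho/r)^{1/4}.
\]
Hence Lemma \ref{lem:cover} and \eqref{eq:allscales} give a constant $L\ge1$, independent of $\eta_0$ and $C_*$, with
\begin{equation}\label{eq:badpart}
 \rho^{2-n}\int_Ze\le L\eta^2(\rho/r)^{1/2}.
\end{equation}
For almost every $y'\in B_\rho(y)\setminus Z$ the pair $(y',\rho)$ is admissible, and $\rho\le4^{l-1}\delta\ep$. The induction hypothesis and the Poincar\'e inequality give
\[
 |u(y')-u_{y,\rho}|\le C_*\eta+Ca(y,2\rho)\le(C_*+C)\eta_0\le\delta,
\]
provided $\eta_0$ is small in terms of $C_*$. Together with \eqref{eq:badpart} this shows
\[
 \rho^{2-n}\int_{B_\rho(y)}|u-u_{y,\rho}|_*\,e\le\delta m,
\]
so we are in case (b). In either case $a(y,\sigma\rho)^2\le m/4$, which implies \eqref{eq:decay}.

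\emph{Step 3: summation.} Let $a_j=a(y,\sigma^jr/4)$. By \eqref{eq:decay},
\[
 a_{j+1}\le\tfrac12a_j+C\eta\sigma^{j/4}
\]
for all $j\ge0$, with a number of exceptions bounded in terms of $\sigma$ and $\delta$. For the exceptional indices, and for $a_0$, we use \eqref{eq:allscales}. It follows that $\sum_ja_j\le C\eta$. Since $y$ is a Lebesgue point, the Poincar\'e inequality gives
\[
 |u(y)-u_{y,r}|\le C\Big(a(y,r)+\sum_{j\ge0}a_j\Big)\le C\eta.
\]
The last constant does not depend on $l$, $\eta_0$ or $C_*$. We take it as $C_*$ and then fix $\eta_0$ as required in Step 2. This closes the induction. The proposition is \eqref{eq:claim} for the pair $(x,R)$.
\end{proof}

\begin{rmk}
The assumption $\ep>0$ is what starts the induction. Because of it we need neither a symmetry of the target nor the antisymmetric structure used in \cite{JWZ}.
\end{rmk}

\begin{prop}\label{prop:super}
Let $u\in H^2(B_{8R}(x))$ and $m=a(x,8R)^2+b(x,8R)^2$. Then
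\[
 R^{2-n}\int_{B_R(x)}|u-u_{x,R}|_*\,e\le Cm^{1+\frac1{2n}}.
\]
\end{prop}

\begin{proof}
The left side is at most $Cm$, so we may assume that $m$ is positive and small. Put $\eta=m^{1/4}$. Then $a(y,4R)\le C\sqrt m\le\eta\le\eta_0$ for every $y\in B_R(x)$. If $y$ is an $(R,\eta)$-tame Lebesgue point, Proposition \ref{prop:point} and the Poincar\'e inequality give $|u(y)-u_{x,R}|\le C\eta$. These points contribute at most $Cm^{5/4}$. By Lemma \ref{lem:cover}, the other points contribute at most
\[
 C\eta^2(m/\eta^2)^{1+\frac1n}=Cm^{1+\frac1{2n}}.\qedhere
\]
\end{proof}

We now return to the flow.

\begin{proof}[Proof of Theorem \ref{thm:small}]
Let $\zeta(x,t)$ be a cutoff function with compact support in space. Since $u\in H^{2,1}_\loc$, we may multiply \eqref{eq:GL} by $\zeta^2\p_tu$ and obtain
\[
 \frac{\dd}{\dd t}\int\zeta^2e+\int\zeta^2\langle G(u)\p_tu,\p_tu\rangle=\int e\,\p_t(\zeta^2)-2\int\zeta\langle\na\zeta\cdot\na u,\p_tu\rangle.
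\]
Let $Q_{2s}(z')$ be a cylinder in the domain of $u$, with $z'=(x',t')$. Then \eqref{eq:coercive} and Young's inequality give
\begin{equation}\label{eq:local}
 \sup_{|t-t'|<s^2}s^{2-n}\int_{B_s(x')}e(\cdot,t)+s^2\big[|\p_tu|^2\big]_{z',s}\le C[e]_{z',2s}.
\end{equation}

Suppose that $Q_{16\rho}(z')\subset Q_r(z)$ and that $\Theta=[e]_{z',16\rho}$ lies in $(0,1]$. Let $\bar u$ be the mean of $u$ on $Q_\rho(z')$. We claim that
\begin{equation}\label{eq:parsuper}
 \big[|u-\bar u|_*\,e\big]_{z',\rho}\le C\Theta^{1+\frac1{4n}}.
\end{equation}
For almost every $t$ in $I=(t'-\rho^2,t'+\rho^2)$, Proposition \ref{prop:super} applies to $u(t)$ on $B_{8\rho}(x')$, with $f=G(u)\p_tu$. Denote its left side by $D(t)$, and its quantity $m$ by $m(t)$. By \eqref{eq:local}, we have $D(t)\le C\Theta$, and the mean of $m(t)$ over $I$ is at most $C\Theta$.

The times with $m(t)>\sqrt\Theta$ therefore fill a fraction at most $C\sqrt\Theta$ of $I$. At the other times, $D(t)\le C\Theta^{1/(4n)}m(t)$. So the mean of $D$ over $I$ is at most $C\Theta^{1+1/(4n)}$. Finally, the bound on $\p_tu$ in \eqref{eq:local} gives $|u(t)_{x',\rho}-\bar u|\le C\sqrt\Theta$ for $t\in I$. This proves \eqref{eq:parsuper}.

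By \eqref{eq:local} there is a constant $C_1$ with $[e+\rho^2|\p_tu|^2]_{z',\rho}\le C_1\Theta$. Choose a new $\sigma\in(0,\frac14)$ such that $\gamma=\sigma/16$ satisfies $C_0C_1\sigma^2\le\gamma^{3/2}$. Let $\delta$ be the corresponding number in Lemma \ref{lem:linear}, and assume $r_0\le\delta$. We apply that lemma with zero source term and $m=C_1\Theta$. In view of \eqref{eq:parsuper}, there is $\theta_1>0$ such that
\begin{equation}\label{eq:step}
 [e]_{z',\sigma\rho}\le\gamma^{3/2}[e]_{z',16\rho}\qquad\text{if }[e]_{z',16\rho}\le\theta_1\text{ and }\rho\notin(\delta\ep,\ep/\delta).
\end{equation}

Now let $z'\in Q_{r/2}(z)$ and $\Theta_j=[e]_{z',\gamma^jr/2}$, so that $\Theta_0\le2^n[e]_{z,r}$. The number of indices $j$ with $\gamma^jr/32\in(\delta\ep,\ep/\delta)$ is at most some $j_0=j_0(\gamma,\delta)$. For these we use the trivial bound $\Theta_{j+1}\le\gamma^{-n}\Theta_j$, and for all others we use \eqref{eq:step}. If $2^n\gamma^{-nj_0}\theta_0\le\theta_1$, induction shows that $\Theta_j\le\theta_1$ for all $j$ and that $\Theta_j\le C\gamma^{3j/2}\Theta_0$. The theorem follows.
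\end{proof}

\section{Existence and partial regularity of weak solutions}\label{sect:exist}

With Theorem \ref{thm:small} at hand, we can follow the scheme of \cite{CS}. The approximate solutions are obtained by the Galerkin method, as in \cite{AS}.

\begin{lemma}\label{lem:approx}
Let $u_0$ be as in Theorem \ref{thm:main} and let $\ep>0$. Then \eqref{eq:GL} has a solution $u$ on $M\times(0,\infty)$ such that $u-u_0\in L^\infty(0,T;H_0^1)\cap H^1(0,T;L^2)$ for all $T<\infty$, $u(0)=u_0$, and
\begin{equation}\label{eq:energy}
 \int_Me_\ep(u(t))+\int_0^t\!\!\int_M\langle G(u)\p_tu,\p_tu\rangle\le E(u_0)\qquad\text{for all }t\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Take linearly independent $\varphi_1,\varphi_2,\ldots\in C_c^\infty(M,\R^K)$ whose span is dense in $H_0^1$. We look for $u^l=u_0+\sum_{i\le l}c_i(t)\varphi_i$ with $c_i(0)=0$ and
\[
 \int_M\big\langle G(u^l)\p_tu^l+\ep^{-2}\na F(u^l),\varphi_i\big\rangle+\langle\na u^l,\na\varphi_i\rangle=0,\qquad1\le i\le l.
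\]
By \eqref{eq:coercive}, the matrix multiplying the derivatives $c_i'$ is invertible. So this system of ordinary differential equations has a local solution. Multiplying by $c_i'$ and summing gives \eqref{eq:energy} with equality, since $F(u_0)=0$. In particular $\|u^l(t)-u_0\|_{L^2}^2\le tE(u_0)/\lambda$, and the solution is global.

A subsequence of $u^l-u_0$ converges weakly in $H^1(0,T;L^2)$ for every $T$, weakly in $H_0^1$ at every time, strongly in $L^2_\loc$, and almost everywhere. The functions $G$, $F$ and $\na F$ are bounded and continuous. Hence the limit solves \eqref{eq:GL} in distributions, and \eqref{eq:energy} holds by lower semicontinuity. The equation gives $\Delta u\in L^2_\loc$, so $u\in H^{2,1}_\loc$.
\end{proof}

\begin{prop}\label{prop:limit}
Let $0<T\le\infty$ and $\ep_k\to0$. Let $u_k$ solve \eqref{eq:GL} with $\ep=\ep_k$ on $M\times(0,T)$, and write $e_k=e_{\ep_k}(u_k)$. Assume that
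\[
 \sup_k\Big(\sup_t\int_Me_k+\int_0^T\!\!\int_M|\p_tu_k|^2\Big)<\infty
\]
and that $u_k\to u$ in $L^2_\loc$. Then $u$ is a weak solution of \eqref{eq:flow}, and conclusions {\rm(2)} and {\rm(3)} of Theorem \ref{thm:main} hold on $M\times(0,T)$.
\end{prop}

\begin{proof}
Since $F(u_k)\to0$ in $L^1_\loc$, the map $u$ takes values in $N$. After passing to a subsequence, the densities $e_k$ converge to a Radon measure $\mu$ on $M\times(0,T)$. It satisfies $\mu(M\times I)\le C|I|$ for every open interval $I$. Define
\[
 \Sigma=\Big\{z:\ \liminf_{r\to0}r^{-n}\mu(Q_r(z))>0\Big\}.
\]

\emph{Step 1: the size of $\Sigma$.} Let $S\subset M\times(0,T)$ be compact, and choose $U\Subset M$ containing its projection. We consider $z\in S$ and radii $r$ which are small in terms of $S$. If $\mu(Q_{2r}(z))<\theta_0r^n$, then $[e_k]_{z,r}\le\theta_0$ for large $k$. Theorem \ref{thm:small} and \eqref{eq:local} then give
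\begin{equation}\label{eq:morrey}
 \int_{Q_s(z')}\big(e_k+s^2|\p_tu_k|^2\big)\le Cr^{-3/2}s^{n+\frac32}\qquad\text{for }z'\in Q_{r/2}(z),\ s\le r/4.
\end{equation}
In particular $Q_{r/2}(z)$ does not meet $\Sigma$. Every point outside $\Sigma$ admits such a radius, so $\Sigma$ is relatively closed. We also see that $\mu(Q_{2r}(z))\ge\theta_0r^n$ for all $z\in\Sigma\cap S$ and all small $r$.

Take a maximal disjoint family of cylinders of equal radius centered in $\Sigma\cap S$. The lower bound shows that, for all small $r$,
\begin{equation}\label{eq:count}
 \Sigma\cap S\ \text{ is covered by at most }C_Sr^{-n}\text{ cylinders of radius }r.
\end{equation}
Thus $\mathcal P^n(\Sigma\cap S)<\infty$. If all centers have the same time coordinate $t$, the cylinders lie in a slab of $\mu$-measure at most $Cr^2$. So a compact subset of $\Sigma_t$ is covered by $O(r^{2-n})$ balls of radius $r$. This proves (3).

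\emph{Step 2: the equation outside $\Sigma$.} By \eqref{eq:morrey}, the Poincar\'e inequality and Campanato's criterion, each point outside $\Sigma$ has a neighborhood on which the $u_k$ are uniformly $\frac34$-H\"older continuous in the parabolic metric, for large $k$. Hence $u_k\to u$ locally uniformly outside $\Sigma$.

Let $\zeta\ge0$ be smooth with compact support outside $\Sigma$, and put
\[
 Y_k=P(u_k)(u_k-u)+\na F(u_k).
\]
On the support of $\zeta$ we have $Y_k\to0$ uniformly. By \eqref{eq:P}, we also have $\langle Y_k,\na F(u_k)\rangle\ge0$, and $\na Y_k-\na(u_k-u)\to0$ in $L^2$ there. Testing \eqref{eq:GL} with $\zeta Y_k$ therefore gives
\[
 \limsup_{k\to\infty}\int\zeta\langle\na u_k,\na u_k-\na u\rangle\le0.
\]
So $\na u_k\to\na u$ strongly in $L^2_\loc$ outside $\Sigma$.

Now test \eqref{eq:GL} with $P(u_k)\varphi$, where $\varphi$ is Lipschitz with compact support outside $\Sigma$. The potential drops out. Since $\na u$ and $G(u)\p_tu$ are tangent to $N$, the limit is
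\begin{equation}\label{eq:weak}
 \int\big\langle G(u)\p_tu-A(u)(\na u,\na u),\varphi\big\rangle+\langle\na u,\na\varphi\rangle=0.
\end{equation}

\emph{Step 3: the equation across $\Sigma$.} Let $\varphi$ be any test function, with support $S$. By \eqref{eq:count}, there are Lipschitz functions $0\le\psi_r\le1$ which vanish near $\Sigma\cap S$, satisfy $|\na\psi_r|\le C/r$, and equal $1$ outside a set $W_r$ of volume at most $Cr^2$. Then
\[
 \int|\varphi||\na u||\na\psi_r|\le C\|\na u\|_{L^2(W_r\cap S)}\longrightarrow0\qquad\text{as }r\to0.
\]
No time derivative of the test function occurs in \eqref{eq:weak}. Inserting $\psi_r\varphi$ and letting $r\to0$, we see that \eqref{eq:weak} holds for $\varphi$.

\emph{Step 4: smoothness outside $\Sigma$.} We work in a coordinate neighborhood of a point outside $\Sigma$, with Euclidean cylinders. There $u$ is $\frac34$-H\"older continuous, and \eqref{eq:morrey} gives
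\[
 \int_{Q_s}\big(|\na u|^2+s^2|\p_tu|^2\big)\le Cs^{n+\frac32}
\]
for all small cylinders. Fix $Q_s=Q_s(z_0)$. Let $L_0$ be the operator
\[
 \sqrt{\det g}\;G(u)\p_t-\p_i\big(\sqrt{\det g}\;g^{ij}\p_j\big)
\]
with its coefficients frozen at $z_0$. On $Q_s$ we have $L_0u=h_0+\diverg h_1$, where
\[
 |h_0|\le C\big(s^{3/4}|\p_tu|+|\na u|^2\big),\qquad|h_1|\le Cs|\na u|.
\]
Hence $\|h_0\|_{L^1(Q_s)}\le Cs^{n+3/2}$ and $\|h_1\|^2_{L^2(Q_s)}\le Cs^{n+7/2}$.

Extend $h_0$ and $h_1$ by zero, and solve $L_0w=h_0+\diverg h_1$ on $\R^n$, with $w=0$ at the initial time of $Q_s$. The gradient of the fundamental solution of $L_0$ has $L^1(\R^n)$-norm at most $Ct^{-1/2}$. We use this bound for $h_0$ and the energy estimate for $h_1$, and get
\[
 \frac1{|Q_s|}\int_{Q_s}|\na w|\le C\big(s^{1/2}+s^{3/4}\big)\le Cs^{1/2}.
\]
Let $\Phi(s)$ be the $L^1$ mean oscillation of $\na u$ on $Q_s(z_0)$. Since $L_0(u-w)=0$ in $Q_s$, the interior estimates for $L_0$ give
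\[
 \Phi(\rho)\le C\frac\rho s\,\Phi(s)+C\Big(\frac s\rho\Big)^{n+2}s^{1/2}\qquad\text{for }\rho\le s/2.
\]
Iteration yields $\Phi(\rho)\le C\rho^{1/2}$, locally uniformly in $z_0$. So $\na u$ is H\"older continuous.

The equation now shows that $u\in H^{2,1}_\loc$, and that
\[
 \p_tu-G(u)^{-1}\Delta u=G(u)^{-1}A(u)(\na u,\na u)
\]
is a linear strongly parabolic system for $u$ with H\"older continuous coefficients and right side. By the interior $L^p$ and Schauder theory for such systems \cite[Chapter VII]{LSU}, $\p_tu$ and $\na^2u$ are H\"older continuous. Repeated use of the Schauder estimates shows that $u$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u_k$ be the solutions from Lemma \ref{lem:approx} for a sequence $\ep_k\to0$. By \eqref{eq:energy}, a subsequence converges to a map $u$ in the senses listed in the proof of that lemma. Property (1) follows by lower semicontinuity. Proposition \ref{prop:limit} gives the remaining assertions.
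\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:long}]
Let $u_k$ and $u$ be as in the preceding proof.

(1) On $\R^n$, translations and parabolic dilations preserve the family of equations \eqref{eq:GL}. So Theorem \ref{thm:small} holds for all centers and all radii, with a single constant $\theta_0$. For $z=(x,t)$ and $r=\sqrt t$, the inequality \eqref{eq:energy} gives $[e_k]_{z,r}\le r^{2-n}E(u_0)$. If $t>(E(u_0)/\theta_0)^{2/(n-2)}$, this is at most $\theta_0$, and hence $z\notin\Sigma$.

(2) Along a subsequence, $u(t_j)$ converges to a map $u_\infty$ weakly in $H^1$ and strongly in $L^2$. Since $\p_tu\in L^2(M\times(0,\infty))$, the translates $u(\cdot,t_j+\cdot)$ converge in $L^2(M\times(0,2))$ to the time-independent map $u_\infty$. Choose $k_j\to\infty$ so that the maps $u_{k_j}(\cdot,t_j+\cdot)$ have the same limit. By Proposition \ref{prop:limit}, $u_\infty$ is a weak solution of \eqref{eq:flow}, and hence is weakly harmonic. It is smooth outside the slice at time $1$ of the corresponding singular set. This slice is closed and has finite $\mathcal H^{n-2}$-measure, because $M$ is compact.
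\end{proof}

\end{document}
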